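\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate,url}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\prt}{\overline{prt}}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The Computational Complexity of Randomized Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that it is NP-hard to compute the public-coin randomized communication complexity $\R(F)$ of a total Boolean function $F$ from its matrix. In fact, for every sufficiently large constant $k$, it is NP-hard to distinguish $\R(F)\le k$ from $\R(F)>2^{k/5}$. Hence, unless $\mathrm{P}=\mathrm{NP}$, there is no constant-factor approximation, and the known semidefinite guarantee $O(4^{\R(F)})$ is optimal up to the constant in the exponent. The same gap holds for distributional complexity, the partition bound, and information complexity. We treat an upper bound on $\R(F)$ as membership in a convex body, prove hardness for the dual problem of validity, and carry it back by a reduction that keeps the gap. The source of hardness is the recent 2-to-1 games theorem with perfect completeness.
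\end{abstract}

\keywords{communication complexity, information complexity, NP-hard, weak membership, weak validity, approximation}
\subjclass[2020]{68Q11, 68Q17, 52B55, 90C60}

\maketitle

\section{Introduction}

The communication complexity of a function is determined by a finite matrix, and one may ask how hard it is to compute from that matrix. Yao raised this question for deterministic protocols in the paper that founded the subject \cite{Yao79}. Hardness was first obtained under cryptographic assumptions \cite{KW09}, and then NP-hardness for partial functions \cite{ILO20}. NP-hardness for total functions came only in 2025 \cite{HIL25,GHM25}. These NP-hardness results concern protocols that never err. To our knowledge the corresponding problem for bounded-error randomized protocols has remained open, even for exact computation. This article settles it in the public-coin model and determines, up to a constant in an exponent, the best approximation guarantee that can be stated in terms of the optimum.

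Our approach resembles that of Friedland and Lim \cite{FL16}. They showed that weak membership in a norm ball or proper cone is as hard as weak membership in its dual, by passing through the problem of deciding whether a linear inequality is valid on the body. Hardness may thus be proved on whichever side is more convenient. Randomized protocols form a convex set, and Section~\ref{sec:dual} explains how upper and lower bounds on communication become membership and validity statements. The reduction in \cite{FL16} cannot be used here as it stands, since it needs very precise answers and its queries are not Boolean matrices. We supply a different reduction.

In Section~\ref{sec:val} we prove that the validity problem is NP-hard with a large gap. This relies on the 2-to-1 games theorem with perfect completeness, from a 2026 preprint \cite{OAI26}. The 4-to-1 theorem of Fei, Minzer, and Wang \cite{FMW26} would serve equally well.

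In Section~\ref{sec:mem} we convert each of these validity instances into a single membership query. The query is a total Boolean matrix, and the gap survives the conversion.

In Section~\ref{sec:main} we deduce the main result, that for every large constant $k$ it is NP-hard to distinguish
\[
\R(F)\le k\qquad\text{from}\qquad \R(F)>2^{k/5}.
\]
Semidefinite programming distinguishes $\R(F)\le k$ from $\R(F)>C4^k$ for an absolute constant $C$, so an exponential gap is the most one could prove. Section~\ref{sec:info} extends the result to distributional complexity, the partition bound, and information complexity.

\section{Protocols, membership, and validity}\label{sec:dual}

Throughout, $[n]=\{1,\dots,n\}$, $\log$ is to base $2$, and $t_+=\max\{t,0\}$. Let $X$ and $Y$ be finite sets. A function $F:X\times Y\to\{0,1\}$ is given to an algorithm as a matrix of $|X||Y|$ bits. A \emph{rectangle} is a set $A\times B\subseteq X\times Y$.

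A \emph{deterministic protocol of cost $k$} is a binary tree of depth at most $k$. At each internal node either Alice, who holds $x\in X$, or Bob, who holds $y\in Y$, selects a child as a function of her or his input. Each leaf carries an output bit. The inputs that reach a given leaf form a rectangle. A \emph{randomized protocol} is a probability distribution on deterministic protocols, that is, the coins are public.

\begin{definition}\label{def:measures}
Let $F:X\times Y\to\{0,1\}$ and let $\mu$ be a probability distribution on $X\times Y$.
\begin{enumerate}[\upshape (i)]
\item The \emph{randomized complexity} $\R(F)$ is the least cost of a randomized protocol that outputs $F(x,y)$ with probability at least $2/3$ for every $(x,y)$.
\item The \emph{distributional complexity} $\D_\mu(F)$ is the least cost of a deterministic protocol that is correct on a set of $\mu$-measure at least $2/3$.
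\item The \emph{relaxed partition bound} $\prt_\mu(F)$, with error $2/5$ \cite{KLLRX15}, is the least total weight $\sum_{Q,o}w_{Q,o}$ of numbers $w_{Q,o}\ge0$, indexed by rectangles $Q$ and bits $o$, such that
\begin{equation}\label{eq:prt}
\sum_{Q\ni(x,y)}(w_{Q,0}+w_{Q,1})\le1\quad\text{for all }(x,y),
\qquad
\E_{(x,y)\sim\mu}\sum_{Q\ni(x,y)}w_{Q,F(x,y)}\ge\frac35 .
\end{equation}
\end{enumerate}
\end{definition}

Giving weight one to each leaf of a deterministic protocol, and fixing the coins of a randomized one, yields
\begin{equation}\label{eq:chain}
\log\prt_\mu(F)\le\D_\mu(F)\le\R(F).
\end{equation}

Let $\mathcal{K}\subseteq\mathbb{R}^{X\times Y}$ be the convex hull of the indicator matrices of all rectangles, including the empty one. It contains $\alpha\beta^\T$ for all $\alpha\in[0,1]^X$ and $\beta\in[0,1]^Y$. The acceptance probabilities of a protocol of cost $k$ form a point of $2^k\mathcal{K}$. So $\R(F)\le k$ implies that $F$ is within $1/3$, entrywise, of $2^k\mathcal{K}$, which is a statement of weak \emph{membership}. To refute it one exhibits a linear inequality that is \emph{valid} on $\mathcal{K}$. We use inequalities of the form introduced by Yao \cite{Yao83}.

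\begin{definition}\label{def:corrupt}
Let $\varepsilon>0$. Probability distributions $\mu_0,\mu_1$ on $X\times Y$ are an \emph{$\varepsilon$-corruption pair} for $F$ if $\mu_1(F=1)=1$, $\mu_0(F=1)\le1/100$, and
\begin{equation}\label{eq:corrupt}
\mu_1(Q)\ge0.95\,\mu_0(Q)-\varepsilon\quad\text{for every rectangle }Q.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:corrupt}
If $\mu_0,\mu_1$ is an $\varepsilon$-corruption pair for $F$ and $\mu=(\mu_0+\mu_1)/2$, then $\prt_\mu(F)\ge1/(8\varepsilon)$.
\end{lemma}
\begin{proof}
Let $w$ satisfy \eqref{eq:prt} and have total weight $S$. Put $a_o=\sum_Qw_{Q,o}\mu_o(Q)$. The first condition in \eqref{eq:prt} gives $a_0\le1$. The two conditions together give $a_0+1/100+a_1\ge6/5$. Now average the first condition over $\mu_1$ and apply \eqref{eq:corrupt}:
\[
1\ge a_1+\sum\nolimits_Qw_{Q,0}\mu_1(Q)\ge a_1+0.95\,a_0-\varepsilon S\ge1.14-\varepsilon S.
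\]
Hence $\varepsilon S\ge0.14>1/8$.
\end{proof}

\section{Validity of rectangle inequalities}\label{sec:val}

The instances on the dual side consist of a reference distribution and $m$ planted distributions. The question is whether a rectangle can avoid a planted distribution while being large for the reference one.

\begin{definition}\label{def:system}
Let $m\ge2$. An \emph{$m$-system} consists of finite sets $X,Y$ and explicitly listed rational probability distributions $\nu,\nu_1,\dots,\nu_m$ on $X\times Y$.
\begin{enumerate}[\upshape (i)]
\item It has \emph{degree at most $\Delta$} if for each $y\in Y$ and $z\in[m]$ there are at most $\Delta$ elements $x$ with $\nu_z(x,y)>0$.
\item It is \emph{$q$-decodable} if there are maps $h:X\to[q]$ and $g:Y\times[q]\to[m]$ such that $g(y,h(x))=z$ whenever $\nu_z(x,y)>0$.
\item It is \emph{$\varepsilon$-mixing} if for all $z\in[m]$, $\alpha:X\to[0,1]$, and $\beta:Y\to[0,1]$,
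\begin{equation}\label{eq:mix}
\E_{\nu_z}[\alpha(x)\beta(y)]\ge\bigl(\E_\nu[\alpha(x)\beta(y)]\bigr)^{m/(m-1)}-\varepsilon .
\end{equation}
\end{enumerate}
\end{definition}

The function $t\mapsto t^{m/(m-1)}$ is the supremum of its tangents, so \eqref{eq:mix} asserts that a family of linear inequalities is valid on $\mathcal{K}$. In a decodable system, on the other hand, each rectangle $\{x:h(x)=c\}\times\{y:g(y,c)\ne z\}$ has $\nu_z$-measure zero.

\begin{theorem}\label{thm:val}
For every $m\ge2$ and $\varepsilon>0$ there are a constant $\Delta$ and a polynomial-time map from 3-CNF formulas to $m$-systems of degree at most $\Delta$ such that satisfiable formulas give $8m^3$-decodable systems and unsatisfiable formulas give $\varepsilon$-mixing systems.
\end{theorem}

The construction is modeled on the sparse gap inner product problem of Canonne, Guruswami, Meka, and Sudan \cite{CGMS17}. They used the invariance principle to show that players who cannot agree on a coordinate may need exponentially more communication. Here the obstacle to agreement is an unsatisfiable game, whose labels we group into blocks as in Dinur, Mossel, and Regev \cite{DMR09}. The proof uses two quoted theorems and two short lemmas.

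A \emph{2-to-1 game} is a bipartite multigraph with sides $\mathcal{U},\mathcal{V}$ and, for each edge $e=(u,v)$, a map $\pi_e:[2n]\to[n]$ under which every element has exactly two preimages. A labeling $\ell$ maps $\mathcal{U}$ to $[2n]$ and $\mathcal{V}$ to $[n]$. It satisfies $e$ if $\pi_e(\ell(u))=\ell(v)$. The \emph{value} of the game is the largest fraction of edges satisfied by one labeling.

\begin{theorem}[{2-to-1 games with perfect completeness \cite[Theorem~1.1]{OAI26}}]\label{thm:2to1}
For every rational $\delta\in(0,1)$ there are a constant $n$ and a polynomial-time map from 3-CNF formulas to 2-to-1 games with label sets $[2n],[n]$ such that satisfiable formulas give value $1$ and unsatisfiable formulas give value at most $\delta$.
\end{theorem}

Replacing $2$ by another fixed integer, such as $4$ in \cite{FMW26}, would change only absolute constants below. We need bounded degrees on one side, which is a standard reduction \cite{MR10}.

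\begin{lemma}\label{lem:degree}
In Theorem~\ref{thm:2to1} one may require every vertex of $\mathcal{V}$ to have degree $d$, where $d$ depends only on $\delta$.
\end{lemma}
\begin{proof}
Apply the theorem with $\delta/2$. There is a constant $d$ such that for every $N$ one can construct, in time polynomial in $N$, a $d$-regular multigraph on $[N]$ whose nontrivial normalized eigenvalues have absolute value at most $\delta/2$ (take a power of the expanders in \cite[Section~2]{Din07}, with loops added). Suppose $v\in\mathcal{V}$ has edges $e_i=(u_i,v)$, $i\in[N]$. Replace $v$ by copies $v_1,\dots,v_N$, and join $u_i$ to $v_j$, with the map $\pi_{e_i}$, once for each occurrence of $j$ as a neighbor of $i$. Value $1$ is preserved.

Given a labeling of the new game, let $\sigma_c$ be the fraction of $i$ with $\pi_{e_i}(\ell(u_i))=c$, and let $\sigma'_c$ be the fraction of $j$ with $\ell(v_j)=c$. By the expander mixing lemma and Cauchy--Schwarz, the satisfied fraction of these $dN$ edges is at most
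\[
\sum\nolimits_c\Bigl(\sigma_c\sigma'_c+\frac\delta2\sqrt{\sigma_c\sigma'_c}\Bigr)\le\max_c\sigma_c+\frac\delta2 .
\]
Labeling $v$ by a maximizing $c$ in the old game shows that the value has grown by at most $\delta/2$.
\end{proof}

For a function $f$ on a product probability space, write $f=\sum_Sf_S$ for its orthogonal (Efron--Stein) decomposition and put
\[
\Inf_i^{\le t}(f)\coloneqq\sum_{S\ni i,\ |S|\le t}\|f_S\|_2^2 .
\]
If $f$ takes values in $[0,1]$, then $\sum_i\Inf_i^{\le t}(f)\le t$. The \emph{maximal correlation} of a pair of random variables $(a,b)$ is the maximum of $\E[\varphi(a)\psi(b)]$ over functions with mean zero and variance one.

\begin{theorem}[Mossel, Borell]\label{thm:mossel}
Let $P$ be a distribution on a finite set $\Omega\times\Omega'$ with maximal correlation at most $\rho<1$, and let $\eta>0$. There are $\tau>0$ and $t\in\mathbb{N}$, depending only on $P,\rho,\eta$, with the following property. For all $n$ and all $f:\Omega^n\to[0,1]$ and $f':(\Omega')^n\to[0,1]$ such that $\min\{\Inf_i^{\le t}(f),\Inf_i^{\le t}(f')\}\le\tau$ for every $i\in[n]$,
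\[
\E_{P^n}[ff']\ge(\E f\cdot\E f')^{1/(1-\rho)}-\eta .
\]
\end{theorem}

This combines two results. By \cite[Theorem~1.14 and Proposition~1.15]{Mos10}, $\E[ff']+\eta$ is at least the probability that two $\rho$-correlated standard Gaussians fall in oppositely directed half-lines of measures $\E f$ and $\E f'$. By Borell's reverse hypercontractive inequality \cite{Bor82,MORSS06}, with both exponents equal to $1-\rho$, this probability is at least $(\E f\cdot\E f')^{1/(1-\rho)}$.

Set $s=8m^2$ and $q=ms=8m^3$. Let $\mathcal{B}$ be the set of maps $b:[q]\to[m]$ that take each value exactly $s$ times. For $z\in[m]$, define a distribution $P_z$ on $[q]^2\times\mathcal{B}$ by choosing $a=(a_1,a_2)$ uniformly, and then choosing $b$ uniformly subject to $b(a_1)=b(a_2)=z$.

\begin{lemma}\label{lem:corr}
Both marginals of $P_z$ are uniform, and its maximal correlation is at most $1/m$.
\end{lemma}
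\begin{proof}
The distribution is invariant under permutations of $[q]$, which act transitively on $\mathcal{B}$ and preserve the event $a_1=a_2$. So $b$ is uniform and independent of that event. The stabilizer of $b$ permutes $S=b^{-1}(z)$ arbitrarily. Hence, given $b$, the pair $a$ has the following law $\kappa_S$: with probability $1/q$ it is a uniform pair of equal elements of $S$, and otherwise it is a uniform pair of distinct elements of $S$.

Consider the Markov chain that moves from $a$ to $a'\sim\kappa_S$, where $S$ is a uniform $s$-subset of $[q]$ containing $a_1$ and $a_2$. Its operator is $\varphi\mapsto\E[\E[\varphi\mid b]\mid a]$. So the square of the maximal correlation is its largest eigenvalue on functions of mean zero.

Fix $a$. Choose a uniform $s$-subset $S^\circ$ of $[q]$ and $a^\circ\sim\kappa_{S^\circ}$, so that $a^\circ$ is uniform on $[q]^2$. Insert into $S^\circ$ those of $a_1,a_2$ that are missing, in exchange for equally many elements of $S^\circ\setminus\{a_1,a_2\}$ chosen uniformly and independently of $a^\circ$. By symmetry the resulting set $S$ is uniform among $s$-sets containing $a_1,a_2$. The exchange is a bijection $S^\circ\to S$, and it takes $a^\circ$ to a pair $a'\sim\kappa_S$. At most two elements are exchanged and each coordinate of $a^\circ$ is uniform on $S^\circ$, so $\Pr[a'\ne a^\circ]\le4/s$. For $\varphi$ of mean zero it follows that
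\[
|\E\varphi(a')|=|\E[\varphi(a')-\varphi(a^\circ)]|\le\frac8s\|\varphi\|_\infty .
\]
This holds for every $a$, so every eigenvalue on such functions is at most $8/s=1/m^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:val}]
The distributions $P_z$ are isomorphic to one another. Apply Theorem~\ref{thm:mossel} to them with $\rho=1/m$ and $\eta=\varepsilon/2$ to obtain $\tau$ and $t$. Choose a rational $\delta\in(0,1)$ with $\delta\le\varepsilon\tau^2/(8t^2)$, and take the game of Lemma~\ref{lem:degree}. Put
\[
X=\mathcal{U}\times[q]^{2n},\qquad Y=\mathcal{V}\times\mathcal{B}^n .
\]
To sample $((u,a),(v,b))$, first choose a uniform edge $e=(u,v)$. Under $\nu$, choose $a$ and $b$ uniformly and independently. Under $\nu_z$, draw $((a_j,a_{j'}),b_i)$ from $P_z$ independently for each $i\in[n]$, where $\{j,j'\}=\pi_e^{-1}(i)$. As $n$ and $q$ are constants, the system is computable in polynomial time. Its degree is at most $\Delta=dq^{2n}$.

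If $\ell$ satisfies every edge, then $h(u,a)=a_{\ell(u)}$ and $g((v,b),c)=b_{\ell(v)}(c)$ show that the system is $q$-decodable.

Suppose now that the value is at most $\delta$. Fix $z,\alpha,\beta$, and write $\alpha_u=\alpha(u,\cdot)$ and $\beta_v=\beta(v,\cdot)$. With influences taken under the uniform measures, define
\[
\Lambda_u=\{j\in[2n]:\Inf_j^{\le2t}(\alpha_u)>\tau/2\},\qquad
\Lambda_v=\{i\in[n]:\Inf_i^{\le t}(\beta_v)>\tau\}.
\]
Then $|\Lambda_u|\le4t/\tau$ and $|\Lambda_v|\le t/\tau$. Call $e=(u,v)$ \emph{bad} if $\pi_e(\Lambda_u)$ meets $\Lambda_v$. Labeling each vertex by a uniform element of its list, or arbitrarily if the list is empty, satisfies each bad edge with probability at least $\tau^2/(4t^2)$. The fraction of bad edges is therefore at most $4t^2\delta/\tau^2\le\varepsilon/2$.

Let $e=(u,v)$ be an edge that is not bad. Group the coordinates of $a$ into the blocks $\pi_e^{-1}(i)$, so that $\alpha_u$ becomes a function $f$ on $([q]^2)^n$. For $I\subseteq[n]$, the component $f_I$ is the sum of the components $(\alpha_u)_S$ with $\pi_e(S)=I$, and these sets have $|S|\le2|I|$. Thus
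\[
\Inf_i^{\le t}(f)\le\sum_{j\in\pi_e^{-1}(i)}\Inf_j^{\le2t}(\alpha_u),
\]
which is at most $\tau$ for $i\in\Lambda_v$. Theorem~\ref{thm:mossel} applies to $f$ and $\beta_v$ and gives
\[
\E_{\nu_z}[\alpha\beta\mid e]\ge(\E\alpha_u\cdot\E\beta_v)^{m/(m-1)}-\varepsilon/2 .
\]
On a bad edge the same inequality holds with $1$ in place of $\varepsilon/2$. Average over $e$ and use Jensen's inequality. Since $\E_e[\E\alpha_u\cdot\E\beta_v]=\E_\nu[\alpha\beta]$, we obtain \eqref{eq:mix}.
\end{proof}

\section{From validity to membership}\label{sec:mem}

A system prescribes an answer $z$ only on the supports of the $\nu_z$, whereas a Boolean matrix must have a value everywhere. If the other entries were filled in carelessly, a decoder would no longer give a cheap protocol. The next theorem is loosely analogous to the reduction from validity to membership in \cite{FL16}.

\begin{theorem}\label{thm:mem}
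Fix $m\ge2$ and $\Delta$, and let $\varepsilon=e^{-m/10^4}$. From an $m$-system of degree at most $\Delta$ one can compute in polynomial time a total Boolean function $F$ and distributions $\mu_0,\mu_1$ on its inputs such that:
\begin{enumerate}[\upshape (i)]
\item if the system is $q$-decodable, then $\R(F)\le\lceil\log q\rceil+\lceil\log m\rceil+21$;
\item if the system is $\varepsilon$-mixing, then $\mu_0,\mu_1$ is an $\varepsilon$-corruption pair for $F$.
\end{enumerate}
\end{theorem}

We use the cheat sheets of Aaronson, Ben-David, and Kothari \cite{ABK16}, in the additively shared form of Anshu et al.\ \cite{Ans16}. The players share $m$ cells, and cell $z$ may contain a certificate that $\nu_z(x,y)>0$. For our purpose the certificate must have $O(\log|X|)$ bits, so that the matrix has polynomial size. It must also be checkable with an amount of communication that does not depend on $\Delta$ or $|X|$. We arrange both by adapting the tensor test of \cite{ALMSS98}.

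Let $N$ be the least integer with $2^N>|X|$ and $2^N\ge100m$. Identify $X$ with a set of nonzero vectors in $\F_2^N$. For $y\in Y$ and $z\in[m]$, list the distinct $x$ with $\nu_z(x,y)>0$, and pad the list with zero vectors to obtain $x_1,\dots,x_\Delta$. Let $\xi_{y,z}\in\F_2^{\Delta N}$ be their concatenation, with entries indexed by $[\Delta]\times[N]$. Put
\[
W=\F_2^\Delta\times\F_2^{\Delta\times\Delta N},
\]
and let $L:\F_2^{\Delta\times\Delta N}\to\F_2^N$ be the linear map $L(T)_j=\sum_iT_{i,(i,j)}$. We say that $(p,T)\in W$ \emph{certifies} $(x,y,z)$ if
\begin{equation}\label{eq:cert}
pp^\T=\diag(p),\qquad T=p\,\xi_{y,z}^\T,\qquad L(T)=x .
\end{equation}
The first equation says that $p$ has at most one nonzero entry, and the second implies $L(T)=\sum_ip_ix_i$. Since $x\ne0$, a certificate exists if and only if $\nu_z(x,y)>0$. It is then unique, and we denote it by $c(x,y,z)$.

Define $F:(X\times W^m)\times(Y\times W^m)\to\{0,1\}$ by
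\[
F\bigl((x,U),(y,V)\bigr)=1\iff U_z+V_z\text{ certifies }(x,y,z)\text{ for some }z\in[m].
\]
Define the two distributions as follows.
\begin{itemize}
\item Under $\mu_0$, draw $(x,y)\sim\nu$, and draw $U,V$ uniformly and independently.
\item Under $\mu_1$, draw $z\in[m]$ uniformly and $(x,y)\sim\nu_z$. Draw $U$ and all $V_{z'}$ with $z'\ne z$ uniformly and independently, and set $V_z=U_z+c(x,y,z)$.
\end{itemize}
We have $|W|^m=2^{m(\Delta+\Delta^2N)}$, which is polynomial in $|X|$ for fixed $m$ and $\Delta$. So $F,\mu_0,\mu_1$ can be written down in polynomial time.

\begin{lemma}\label{lem:test}
Suppose both players know $z$. There is a public-coin test in which Alice sends $20$ bits, and Bob accepts with probability $1$ if $U_z+V_z$ certifies $(x,y,z)$ and with probability less than $1/3$ otherwise.
\end{lemma}
\begin{proof}
Write $(p,T)=U_z+V_z$. Draw independent uniform $r,r'\in\F_2^\Delta$, $\sigma\in\F_2^{\Delta N}$, and $\omega\in\F_2^N$. Each of the five bits
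\[
r^\T p,\qquad (r')^\T p,\qquad r^\T\diag(p)r',\qquad r^\T T\sigma,\qquad \omega^\T(L(T)+x)
\]
is the sum of a bit known to Alice and a bit known to Bob. Alice sends her five summands. Bob, who knows $\xi_{y,z}$, checks that
\[
(r^\T p)\bigl((r')^\T p\bigr)=r^\T\diag(p)r',\qquad
r^\T T\sigma=(r^\T p)(\xi_{y,z}^\T\sigma),\qquad
\omega^\T(L(T)+x)=0 .
\]
These checks pass if \eqref{eq:cert} holds. A nonzero linear or bilinear form over $\F_2$ is nonzero at a uniform point with probability at least $1/4$. So if one of the equations in \eqref{eq:cert} fails, the corresponding check fails with probability at least $1/4$. Four independent rounds suffice, since $(3/4)^4<1/3$.
\end{proof}

The second lemma says that a large rectangle cannot constrain more than a few of the $m$ cells.

\begin{lemma}\label{lem:cells}
Let $Q$ be a rectangle of inputs to $F$ with $\lambda\coloneqq\mu_0(Q)>0$. There are functions $\alpha_z:X\to[0,1]$ and $\beta_z:Y\to[0,1]$, $z\in[m]$, such that, for uniform $z$,
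\begin{align}
\mu_1(Q)&\ge\E_z\E_{\nu_z}[\alpha_z\beta_z],\label{eq:cells1}\\
\E_z\E_\nu[\alpha_z\beta_z]&\ge\lambda\Bigl(1-2\sqrt{\ln(1/\lambda)/m}\Bigr).\label{eq:cells2}
\end{align}
\end{lemma}
\begin{proof}
Write $Q=A\times B$. Let $A_x=\{U:(x,U)\in A\}$ and $\alpha(x)=|A_x|/|W|^m$. If $\alpha(x)>0$, draw $U$ uniformly from $A_x$, and let $\varphi_{x,z}$ be the density of $U_z$ with respect to the uniform distribution on $W$. If $\alpha(x)=0$, let $\varphi_{x,z}=1$. The total variation distance of this density from uniform is
\[
\theta_{x,z}=\E_{w\in W}\bigl(1-\varphi_{x,z}(w)\bigr)_+ .
\]
Define $\beta(y)$, $\varphi'_{y,z}$, and $\theta'_{y,z}$ from $B$ in the same way, so that $\lambda=\E_\nu[\alpha\beta]$. Put
\[
\alpha_z(x)=\alpha(x)(1-2\theta_{x,z})_+,\qquad\beta_z(y)=\beta(y)(1-2\theta'_{y,z})_+ .
\]

Condition $\mu_1$ on $x,y,z$, and abbreviate $c=c(x,y,z)$, $\theta=\theta_{x,z}$, $\theta'=\theta'_{y,z}$. Given $U_z=w$, we have $V_z=w+c$, and all the other cells are independent and uniform. So the conditional probability of $Q$ is
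\[
\alpha(x)\beta(y)\,\E_w\bigl[\varphi_{x,z}(w)\varphi'_{y,z}(w+c)\bigr].
\]
For nonnegative numbers, $\varphi\varphi'\ge1-(1-\varphi)_+-(1-\varphi')_+$. The last expectation is therefore at least $(1-\theta-\theta')_+$. This in turn is at least $(1-2\theta)_+(1-2\theta')_+$, because $4\theta\theta'\le\theta+\theta'$ when $\theta,\theta'\le1/2$. This proves \eqref{eq:cells1}.

For $U$ uniform on a nonempty $A_x$, Pinsker's inequality and subadditivity of the entropy $H$, in nats, give
\[
2\sum_z\theta_{x,z}^2\le\sum_z\bigl(\ln|W|-H(U_z)\bigr)\le m\ln|W|-H(U)=\ln\frac1{\alpha(x)} .
\]
Hence $\E_z[2\theta_{x,z}]\le\sqrt{2\ln(1/\alpha(x))/m}$, and similarly for $\theta'$. We also have $\alpha_z\beta_z\ge\alpha\beta(1-2\theta-2\theta')$. Using $\sqrt a+\sqrt b\le\sqrt{2(a+b)}$, we get
\[
\E_z[\alpha_z(x)\beta_z(y)]\ge\alpha(x)\beta(y)-\frac2{\sqrt m}\,\Phi\bigl(\alpha(x)\beta(y)\bigr),
\qquad\Phi(t)\coloneqq t\sqrt{\ln(1/t)},
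\]
with $\Phi(0)=0$. The derivative $\sqrt{\ln(1/t)}-1/(2\sqrt{\ln(1/t)})$ is decreasing, so $\Phi$ is concave on $[0,1]$. Averaging over $\nu$ and applying Jensen's inequality gives \eqref{eq:cells2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mem}]
For (i), let $h,g$ be as in Definition~\ref{def:system}(ii). Alice sends $h(x)$ and Bob replies with $z^\star=g(y,h(x))$. They run the test of Lemma~\ref{lem:test} on cell $z^\star$, and Bob announces the result. The cost is as claimed. If $F=1$, then some cell $z$ holds a certificate, so $\nu_z(x,y)>0$, whence $z^\star=z$ and the test accepts. If $F=0$, then cell $z^\star$ holds no certificate, and the test accepts with probability less than $1/3$.

For (ii), note that $F=1$ on the support of $\mu_1$. Under $\mu_0$ each $U_z+V_z$ is uniform on $W$, and certificates are unique, so $\mu_0(F=1)\le m/|W|\le m2^{-N}\le1/100$. Let $Q$ be a rectangle and $\lambda=\mu_0(Q)$. If $\lambda<\varepsilon$, then \eqref{eq:corrupt} is trivial. Otherwise $\ln(1/\lambda)\le m/10^4$, and the right side of \eqref{eq:cells2} is at least $0.98\lambda$. By \eqref{eq:cells1}, \eqref{eq:mix}, and Jensen's inequality,
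\[
\mu_1(Q)\ge\E_z\bigl(\E_\nu[\alpha_z\beta_z]\bigr)^{m/(m-1)}-\varepsilon\ge(0.98\lambda)^{m/(m-1)}-\varepsilon .
\]
Since $m\ge2$, we have $(0.98\lambda)^{1/(m-1)}\ge0.98\,e^{-2/10^4}>0.97$. Thus $\mu_1(Q)\ge0.95\lambda-\varepsilon$.
\end{proof}

\section{Approximation of randomized communication complexity}\label{sec:main}

Composing the two reductions gives our main result.

\begin{theorem}\label{thm:main}
For every sufficiently large integer $k$ there is a polynomial-time map from 3-CNF formulas to pairs $(F,\mu)$, where $F$ is a total Boolean function and $\mu$ is a distribution on its inputs, such that:
\begin{enumerate}[\upshape (i)]
\item if the formula is satisfiable, then $\R(F)\le k$;
\item if it is unsatisfiable, then $\R(F)\ge\log\prt_\mu(F)\ge10^{-4}\,2^{(k-27)/4}-3>2^{k/5}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $j=\lfloor(k-24)/4\rfloor$, $m=2^j$, and $\varepsilon=e^{-m/10^4}$. Apply Theorem~\ref{thm:val} and then Theorem~\ref{thm:mem}, and set $\mu=(\mu_0+\mu_1)/2$. In the satisfiable case $q=2^{3j+3}$, so $\R(F)\le4j+24\le k$. In the other case Lemma~\ref{lem:corrupt} gives $\log\prt_\mu(F)\ge m/10^4-3$. It remains to use $j\ge(k-27)/4$ and \eqref{eq:chain}.
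\end{proof}

\begin{corollary}
For every sufficiently large constant $k$, deciding whether $\R(F)\le k$ is NP-complete.
\end{corollary}
\begin{proof}
Only membership in NP needs proof. The condition $\R(F)\le k$ is the feasibility of a linear program with one nonnegative variable for each deterministic protocol of cost $k$ and $|X||Y|+1$ further constraints, all with coefficients $0$ or $1$. A basic feasible solution involves at most $|X||Y|+1$ protocols and has weights of polynomial bit length. It serves as a witness.
\end{proof}

Call an algorithm a \emph{$G$-approximation} if on input $F$ it returns a number between $\R(F)$ and $G(\R(F))$. The positive half of the next corollary is a known consequence of the relation between margin and communication \cite{LS09}. We include its proof for comparison.

\begin{corollary}
There is a polynomial-time $G$-approximation with $G(k)=O(4^k)$. Unless $\mathrm{P}=\mathrm{NP}$, there is none with $G$ nondecreasing and $G(k)=2^{o(k)}$. In particular, $\R(F)$ is NP-hard to approximate within any constant factor.
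\end{corollary}
\begin{proof}
For the negative statements, choose a large $k$ with $G(k)\le2^{k/5}$ and apply Theorem~\ref{thm:main}.

For the algorithm, let $\gamma$ be the largest number for which there are vectors $a_x,b_y$ of Euclidean norm at most one with $(2F(x,y)-1)\langle a_x,b_y\rangle\ge\gamma$ for all $x,y$. We have $\gamma\ge|X|^{-1/2}$, and semidefinite programming determines $\gamma$ within a factor of two in polynomial time.

The $\pm1$ output matrix of a deterministic protocol of cost $k$ is a signed sum of at most $2^k$ rectangles. So it equals $2^k\langle a_x,b_y\rangle$ for vectors of norm at most one, and direct sums extend this to mixtures of protocols. Hence $\gamma\ge2^{-\R(F)}/3$.

Conversely, pad the optimal vectors to unit length without changing the inner products $\langle a_x,b_y\rangle$. Testing whether $a_x$ and $b_y$ lie on the same side of a public random hyperplane gives $F(x,y)$ with probability at least $1/2+\gamma/\pi$. A majority vote gives $\R(F)\le C\gamma^{-2}$ for an absolute constant $C$. The algorithm returns an upper estimate of $C\gamma^{-2}$.
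\end{proof}

\section{Approximation of information complexity}\label{sec:info}

Theorem~\ref{thm:main} bounds the largest quantity in \eqref{eq:chain} from above and the smallest from below. It therefore applies to everything in between. One example is $\D_\mu(F)$, the optimization problem dual to $\R(F)$ under Yao's minimax principle. Another is the logarithm of the \emph{partition bound} of Jain and Klauck \cite{JK10}. That bound is defined as in \eqref{eq:prt}, but with equality in the first condition and with the inner sum in the second required to be at least $2/3$ at every input.

For information complexity we need one more quoted result. Let $\IC_\mu(F)$ be the infimum of $I(\Pi;x\mid y)+I(\Pi;y\mid x)$ over protocols, with public and private coins, that err with probability at most $1/3$ when $(x,y)\sim\mu$. Here $\Pi$ denotes the transcript together with the public coins. Let $\IC(F)=\sup_\mu\IC_\mu(F)$. Information is bounded by communication, so $\IC(F)\le\R(F)$. Kerenidis, Laplante, Lerays, Roland, and Xiao \cite{KLLRX15} proved that there is an absolute constant $c>0$ with
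\begin{equation}\label{eq:ic}
\IC_\mu(F)\ge c\bigl(\log\prt_\mu(F)-1\bigr)-1 .
\end{equation}
This is their main theorem with error $1/3$ and slack parameter $1/45$, so that the partition error is $1/3+3/45=2/5$.

\begin{corollary}
Let $M$ be any one of $\D_\mu(F)$, $\log\prt_\mu(F)$, the logarithm of the partition bound, $\IC_\mu(F)$, and $\IC(F)$. For every sufficiently large constant $k$, it is NP-hard to distinguish $M\le k$ from $M>2^{k/5}$.
\end{corollary}
\begin{proof}
Each of these quantities is at most $\R(F)$. By \eqref{eq:chain}, \eqref{eq:ic}, and the definitions, each is at least $\Omega(\log\prt_\mu(F))-O(1)$. In case (ii) of Theorem~\ref{thm:main} this is $\Omega(2^{k/4})$, which exceeds $2^{k/5}$ for large $k$.
\end{proof}

\section{Conclusion}

We have shown that randomized communication complexity and its dual, distributional complexity, are NP-hard to approximate with the same exponential gap and on the same instances. Changing the error from $1/3$ to any other constant in $(0,1/2)$ changes $\R(F)$ by at most a constant factor, so an exponential gap persists. The protocol in the satisfiable case never rejects an input with $F=1$, so the result also covers one-sided error.

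Two questions remain. The best exponent achievable in polynomial time lies between $1/4$ and $2$, and we do not know its value. Our argument also does not cover private coins. In that model a matrix with $N$ distinct rows has complexity $\Omega(\log\log N)$, which hides any gap between two constants.

\end{document}
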